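\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Edge fluctuations for Coulomb gases\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the plane, at the determinantal temperature, the law of the farthest particle of a radial Coulomb gas can be computed from independent random variables. In dimension $d\geq3$ no temperature is known to be solvable, and at fixed temperature only upper bounds on the position of this particle were available. We prove that it has Gumbel fluctuations for every $d\geq 3$, every inverse temperature $\beta>0$ and every regular potential, radial or not, and that the outermost particles converge to a Poisson point process. The centering is identified, including its constant term, which is given by the bulk free energy per particle. We also find the asymptotics of all correlation functions, uniformly outside a boundary layer of the droplet. No uniqueness or mixing assumption is made on the Gibbs states.
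\end{abstract}

\noindent\textit{2020 MSC:} {\small 60G55; 60G70; 60K35; 82B21}

\vspace{3mm}
\hrule

\section{Introduction}

This article is about the particles of a Coulomb gas in $\R^d$, $d\geq 3$, that lie farthest from the support of the equilibrium measure. It has two aims. The first is to show that the Gumbel law, known for random normal matrices, depends neither on exact solvability, nor on radial symmetry, nor on weak coupling. The second is to explain how the limit can be identified at temperatures where the gas itself is not understood and is expected to crystallize. The outermost particles form a dilute vapor above a dense phase, and we show that the activity of this vapor is determined by the free energy of the dense phase alone.

We begin with what is known. In the plane and for $\beta=2$, Kostlan's description of the moduli \cite{Kostlan} led Rider \cite{Rider} to the Gumbel law for the Ginibre ensemble. Chafaï and Péché \cite{CP} treated other radial potentials, García-Zelada \cite{GZ} showed how the law and the speed vary with the potential, and sharper asymptotics can be found in \cite{MM}. Universality away from the determinantal temperature was raised in \cite{CP} and conjectured, in the plane, by Chafaï and Ferré \cite{CF}. The Coulomb gas on the line is solvable and has a different limit law \cite{Dhar}. In any dimension, Lambert \cite{Lambert} obtained Poisson statistics at the edge in the mean-field regime, where the interaction between neighboring particles vanishes in the limit. At fixed temperature, Ameur \cite{Ameur} for $d=2$ and Thoma \cite{Thoma2} for $d\geq 2$ proved that all particles lie within $O(\sqrt{\log n})$ interparticle spacings of the support, and Thoma asked for a matching lower bound. We know of no earlier limit law in dimension $d\geq3$ at any fixed temperature.

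Here is the model. Fix $d\geq3$, $\beta>0$ and a potential $V:\R^d\to\R$. Let $g(x)=c_d|x|^{2-d}$, with $c_d$ chosen so that $-\Delta g$ is the Dirac mass at the origin. Put
\[R=n^{1/d}\quad\mbox{and}\quad V_n(x)=R^2V(x/R).\]
The Coulomb gas is the random vector $(X_1,\dots,X_n)$ with density proportional to $e^{-\beta H}$, where
\[H(x_1,\dots,x_N)=\sum_{i<j}g(x_i-x_j)+\sum_iV_n(x_i).\]
We write $Z_{n,N}=\frac1{N!}\int_{(\R^d)^N}e^{-\beta H}$. This is the scaling of \cite{LS1,AS,Thoma2}: the distance between neighbors and their interaction are both of order one.

The empirical measure of the points $X_i/R$ converges to the probability measure $\mu_V$ that minimizes $\frac12\iint g(x-x')\dd\nu(x)\dd\nu(x')+\int V\dd\nu$. Its support $\Sigma$ is the \emph{droplet}. The measure $\mu_V$ is characterized by the existence of a constant $c_V$ such that
\[\zeta_V=g*\mu_V+V-c_V\]
is non-negative and vanishes on $\Sigma$, see \cite{Serfaty}. The rescaled objects are $\Sigma_n=R\Sigma$, $\zeta_n(x)=R^2\zeta_V(x/R)$ and the image $\mu_n$ of $n\mu_V$ under $x\mapsto Rx$. We write $\delta(x)=\operatorname{dist}(x,\Sigma_n)$.

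The article is organized as follows. Section \ref{sec:results} states the results. Section \ref{sec:structure} introduces the random electric potential and its infinite-volume versions, and explains the strategy. The proofs occupy three sections. Section \ref{sec:bounds} bounds the potential, Section \ref{sec:sumrule} computes its value outside a flat edge, and Section \ref{sec:gumbel} deduces the main theorems. Section \ref{sec:app} contains two appendices on the free energy.

\section{Behavior of the farthest particles}\label{sec:results}

The potential is always assumed to satisfy the following non-degeneracy conditions.

\begin{definition}[Regular potentials]
A potential $V\in C^3(\R^d)$ is \emph{regular} if
\begin{itemize}
\item $\liminf_{|x|\to\infty}V(x)/\log|x|>0$,
\item $\Sigma$ is the closure of a bounded open set with $C^3$ boundary,
\item $\mu_V$ has density $\Delta V\,1_\Sigma$, with $\Delta V>0$ on $\Sigma$, and
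\item $\zeta_V>0$ outside $\Sigma$.
\end{itemize}
\end{definition}

The droplet may have holes and several components. We denote by $\sigma$ the surface measure of $\partial\Sigma$, by $\mathbf n(p)$ the outer normal at $p\in\partial\Sigma$, and by $m(p)=\Delta V(p)$ the density at that point.

The constants in the theorems involve one thermodynamic function. For a bounded Borel set $\Omega$, endow the finite configurations in $\Omega$ with the measure $\mathrm d\omega=\sum_{N\geq0}\frac1{N!}\,\mathrm dx_1\cdots\mathrm dx_N$. If a point process $\omega$ on $\Omega$ has density $j$ with respect to this measure, let $\Ent(\omega)=\E\log j(\omega)$. Otherwise let $\Ent(\omega)=\infty$. If $\omega=\{x_i\}$ has constant intensity $m$, let
\[\mathcal E(\omega)=\E\sum_{i<j}g(x_i-x_j)-\frac{m^2}2\iint_{\Omega^2}g(x-x')\dd x\dd x'.\]

\begin{definition}[Free energy and vapor activity]
Let $F_m(\Omega)$ be the infimum of $\beta\mathcal E+\Ent$ over the point processes on $\Omega$ of constant intensity $m>0$. With $B_L$ the ball of radius $L$, define
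\[f(m)=\lim_{L\to\infty}\frac{F_m(B_L)}{|B_L|},\qquad \kappa(m)=-\frac{f(m)}{\beta m}\qquad\mbox{and}\qquad\lambda(m)=e^{f(m)/m}=e^{-\beta\kappa(m)}.\]
\end{definition}

This is the positive-temperature form of the uniform electron gas of Lewin, Lieb and Seiringer \cite{LLS}. Subsection \ref{sub:free} shows that the limit exists and is continuous in $m$. Subsection \ref{sub:harmonic} shows that $f$ is the usual free energy of the one-component plasma.

\subsection{Gumbel behavior}

Let $u_n$ be the solution of $\sqrt{u_n}\,e^{u_n}=n^{1-1/d}$, so that
\[u_n=\tfrac{d-1}d\log n-\tfrac12\log\left(\tfrac{d-1}d\log n\right)+o(1).\]
We start with the analogue of the spectral radius.

\begin{theorem}[Gumbel fluctuations for radial potentials]\label{th:radial}
Let $d\geq3$ and $\beta>0$, and let $V$ be regular and radial. Let $r_*$ be the outer radius of $\Sigma$, let $m$ be the value of $\Delta V$ at that radius, and define
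\[A=\frac{|\mathbb S^{d-1}|\,r_*^{d-1}\,\lambda(m)}{\sqrt{2\beta m}}.\]
Then, for every $t\in\R$,
\[\lim_{n\to\infty}\mathbb P\left(\sqrt{2\beta mu_n}\left(\max_i|X_i|-r_*n^{1/d}-\sqrt{\frac{2u_n}{\beta m}}\right)\leq t\right)=\exp\left(-Ae^{-t}\right).\]
\end{theorem}

Without symmetry, the height of a particle above the droplet can be measured either by $\zeta_n$ or by $\delta$. Both choices lead to the Gumbel law.

\begin{theorem}[Gumbel fluctuations for general potentials]\label{th:general}
Let $d\geq3$ and $\beta>0$, and let $V$ be regular. Consider the measure
\[\mathrm d\alpha(p)=\frac{\lambda(m(p))}{\sqrt{2\beta m(p)}}\dd\sigma(p)\]
on $\partial\Sigma$. Then, as point processes on $\R^d\times\R$,
\[\left\{\left(X_i/R,\ \beta\zeta_n(X_i)-u_n\right):1\leq i\leq n\right\}\xrightarrow[n\to\infty]{\mathrm{law}}\mathcal P,\]
where $\mathcal P$ is Poisson with intensity $\mathrm d\alpha(p)\,e^{-s}\dd s$. Moreover, for every $t\in\R$,
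\[\lim_{n\to\infty}\mathbb P\left(\max_i\beta\zeta_n(X_i)-u_n\leq t\right)=\exp\left(-\alpha(\partial\Sigma)e^{-t}\right).\]
Finally, let $m_*=\min_{\partial\Sigma}m$ and let $r_n>0$ be the solution of
\begin{equation}\label{eq:rn}
n^{1-1/d}\int_{\partial\Sigma}\frac{\lambda(m(p))}{\beta m(p)r_n}\,e^{-\beta m(p)r_n^2/2}\dd\sigma(p)=1.
\end{equation}
Then, for every $t\in\R$,
\[\lim_{n\to\infty}\mathbb P\left(\beta m_*r_n\left(\max_i\operatorname{dist}(X_i,\Sigma_n)-r_n\right)\leq t\right)=\exp\left(-e^{-t}\right).\]
\end{theorem}

Since $r_n^2\sim\frac{2(d-1)}{d\beta m_*}\log n$, the last statement contains the lower bound asked for in \cite{Thoma2}, for $d\geq3$ and fixed $\beta$, with the sharp constant.

\subsection{Behavior outside the droplet}

Both theorems come from a description of the gas in the whole exterior of the droplet. Let $\ell$ be the harmonic function on $\R^d\setminus\Sigma$, continuous up to the boundary, such that
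\[\ell(p)=\kappa(m(p))\ \mbox{ on }\partial\Sigma\qquad\mbox{and}\qquad\ell(x)=\ell(\infty)+O(|x|^{1-d})\ \mbox{ as }x\to\infty\]
for some constant $\ell(\infty)$. The bounded solutions of this Dirichlet problem form a one-parameter family, and the second condition selects the only one with no flux at infinity. If $\Delta V$ is constant on $\partial\Sigma$, then $\ell$ is constant.

Let $\rho_{n,k}$ be the $k$-point correlation function, that is, $n!/(n-k)!$ times the density of $(X_1,\dots,X_k)$.

\begin{theorem}[Exterior correlation functions]\label{th:corr}
Let $d\geq3$ and $\beta>0$, and let $V$ be regular. Fix $k\geq1$ and any sequence $D_n\to\infty$. Then
\[\rho_{n,k}(x_1,\dots,x_k)=(1+o(1))\prod_{i<j}e^{-\beta g(x_i-x_j)}\prod_{i=1}^ke^{-\beta\ell(x_i/R)-\beta\zeta_n(x_i)},\]
uniformly over the points with $\delta(x_1),\dots,\delta(x_k)\geq D_n$. Furthermore,
\begin{equation}\label{eq:ratio}
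\log\frac{Z_{n,n-1}}{Z_{n,n}}=\beta c_Vn^{2/d}-\beta\ell(\infty)+o(1).
\end{equation}
\end{theorem}

In the plane, a tail of the density whose prefactor involves the bulk free energy has been predicted in the physics literature \cite{CFTW}. It carries an additional power of the distance, caused by the logarithmic image charge. Our proof uses that $g$ is positive and vanishes at infinity, and it does not apply to $d=2$.

\section{Gibbsian structure}\label{sec:structure}

Throughout, $n$ is large. The constants $c,C>0$ may depend on $d,\beta,V$ and on fixed parameters such as $k$, but not on $n$ or on the points considered. Configurations are identified with their counting measures, and absolutely continuous measures with their densities.

The function $\zeta_V$ is $C^1$, vanishes on $\Sigma$ and solves $\Delta\zeta_V=\Delta V$ outside $\Sigma$. By Schauder's estimates it is $C^{2,1/2}$ up to $\partial\Sigma$ from the outside, so that
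\begin{equation}\label{eq:taylor}
\zeta_V(p+y\mathbf n(p))=\tfrac12m(p)y^2+O(y^{5/2})\quad\mbox{as }y\to0^+,
\end{equation}
uniformly in $p$. Together with the growth of $V$ and the positivity of $\zeta_V$, this gives
\begin{equation}\label{eq:zeta}
\zeta_n\geq cR^2\log(1+\delta^2/R^2)\qquad\mbox{and}\qquad e^{-\beta\zeta_n}\leq C(1+\delta)^{-d-2}.
\end{equation}
The second bound follows from the first because $R^2\log(1+\delta^2/R^2)$ increases with $R$. \emph{Until the last step of the proof of Theorem \ref{th:corr}, we assume in addition that $\Delta V$ is bounded above.}

Fix a smooth radial probability density $\eta$ that is positive on $B_1$ and zero outside. Write $u^\eta=\eta*u$, $\eta_K=K^{-d}\eta(\cdot/K)$ and $g_K=g-g*\eta_K$. By Newton's theorem, $g_K$ is non-negative and vanishes outside $B_K$. Every distribution $u$ satisfies
\begin{equation}\label{eq:split}
u=\eta_K*u-g_K*\Delta u.
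\end{equation}

\subsection{The potential of the finite gas}

For a finite configuration $\omega$, define
\[I(\omega)=\int_{\R^d}e^{-\beta(V_n+g*\omega)},\qquad a(\omega)=R^2c_V+\frac1\beta\log\frac{I(\omega)}n,\]
\[\psi_\omega=g*(\omega-\mu_n)+a(\omega)\qquad\mbox{and}\qquad w_\omega=e^{-\beta(\psi_\omega+\zeta_n)}=\frac n{I(\omega)}e^{-\beta(V_n+g*\omega)}.\]
Thus $\psi_\omega$ is the electric potential of $\omega-\mu_n$, with the additive constant fixed by $\int w_\omega=n$, in the spirit of Widom's insertion method \cite{Widom}. Let $\xi=\{X_1,\dots,X_n\}$ and $\xi^{(k)}=\{X_1,\dots,X_{n-k}\}$. Given the other particles, $X_n$ has density $w_{\xi^{(1)}}/n$. Hence, for $F\geq0$,
\begin{equation}\label{eq:insert}
\E\sum_{x\in\xi}F(x,\xi)=\E\int F(x,\xi^{(1)}\cup x)\,w_{\xi^{(1)}}(x)\dd x.
\end{equation}

\begin{lemma}[Adding one particle]\label{lem:add}
For all $\omega$ and $x$, we have $0\leq a(\omega)-a(\omega\cup x)\leq C$. Consequently,
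\begin{equation}\label{eq:add}
|\psi^\eta_{\omega\cup x}-\psi^\eta_\omega|\leq C\qquad\mbox{and}\qquad\psi_{\xi^{(k)}}\geq\psi_\xi^\eta-C.
\end{equation}
\end{lemma}

\begin{proof}
Since $g\geq0$, we have $I(\omega\cup x)\leq I(\omega)$. The function $u=V_n+g*\omega$ satisfies $\Delta u\leq C$, so $u(x')+C$ is at least the mean of $u$ over $B_3(x')\setminus B_2(x')$. For $x'\in B_1(x)$ this annulus avoids $B_1(x)$, and Jensen's inequality gives $e^{-\beta u(x')}\leq C\int_{B_1(x)^c}e^{-\beta u}$. Therefore
\[I(\omega)\leq C\int_{B_1(x)^c}e^{-\beta u}\leq CI(\omega\cup x).\]
The first bound in \eqref{eq:add} follows because $g^\eta$ is bounded. The second follows from the first and from \eqref{eq:split}, which gives $\psi_\omega=\psi_\omega^\eta+g_1*(\omega-\mu_n)\geq\psi^\eta_\omega-C$.
\end{proof}

\subsection{Infinite states}

We write $y$ for the last coordinate of $x\in\R^d$ and $\mathbf e$ for the last basis vector. Translations orthogonal to $\mathbf e$ are called horizontal.

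\begin{definition}[Edge and bulk states]
Let $m>0$. Put $(\mu,\zeta)=(m1_{y<0},\,my_+^2/2)$ in the \emph{edge} case and $(\mu,\zeta)=(m,0)$ in the \emph{bulk} case. A \emph{state of density $m$} is a random element $\psi$ of $L^1_{\rm loc}(\R^d)$ with the following properties.
\begin{itemize}
\item[\rm(S1)] The distribution $\xi=\mu-\Delta\psi$ is a locally finite counting measure.
\item[\rm(S2)] There is $\theta_0>0$ such that $\sup_x\E e^{\theta\psi^\eta(x)}\leq C_\theta<\infty$ for every $\theta\in(-\infty,\theta_0]$.
\item[\rm(S3)] With $w=e^{-\beta(\psi+\zeta)}$, every measurable $F\geq0$ satisfies
\[\E\sum_{x\in\xi}F(x,\psi)=\E\int F\big(x,\psi+g(\cdot-x)\big)\,w(x)\dd x.\]
\end{itemize}
\end{definition}

Condition (S3) is the Georgii--Nguyen--Zessin equation \cite{NZ}, written for the potential. Pointwise values are defined by $\psi=\psi^\eta+g_1*(\xi-\mu)\geq\psi^\eta-C$. Iterating (S3) shows that $\xi$ is simple, with correlation functions
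\begin{equation}\label{eq:rhok}
\rho_k(x_1,\dots,x_k)=\prod_{i<j}e^{-\beta g(x_i-x_j)}\,\E\prod_iw(x_i)\leq C\prod_ie^{-\beta\zeta(x_i)}.
\end{equation}
It follows that $\E|\psi(x)|\leq C$ and that all moments of $\int_{B_1(x)}|\psi|$ are bounded uniformly in $x$. In particular, for $j\geq0$ and $K\geq1$,
\begin{equation}\label{eq:smooth}
\Big\|\sup_{B_K(x)}|\nabla^j\eta_K*\psi|\Big\|_{L^2(\mathbb P)}\leq C_jK^{-j}.
\end{equation}
There may be many edge states. The key fact is that they cannot be told apart from far outside.

\begin{theorem}[Sum rule for the exterior potential]\label{th:sumrule}
If $\psi$ is a horizontally stationary edge state of density $m$, then $\psi^\eta(y\mathbf e)\to\kappa(m)$ in $L^2(\mathbb P)$ as $y\to\infty$.
\end{theorem}

\subsection{Idea of the proofs}

By \eqref{eq:insert}, the density of the gas is essentially $e^{-\beta\zeta_n}\E e^{-\beta\psi_\xi}$. So Theorem \ref{th:corr} says that $\psi_\xi$ is close to the deterministic function $\ell(\cdot/R)$ outside the droplet. We first show by a maximum principle that $\psi_\xi$ is of order one everywhere. Its local limits at the boundary are then edge states. Since $\psi_\xi$ is almost harmonic outside the droplet, it is enough to prove Theorem \ref{th:sumrule}.

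That theorem combines two identities. A balance of forces across the edge equates the exterior potential with a stress in a stationary bulk state. Force balances of this kind for jellium surfaces go back to Budd and Vannimenus \cite{BV}. The same stress is the first variation of the free energy when the bulk state is stretched and particles are added or removed to restore its density. Since every stationary bulk state minimizes the free energy, this variation equals $f(m)$.

\section{Proofs of the potential bounds}\label{sec:bounds}

The use of a maximum principle for expectations is inspired by Thoma's proof that $e^{\beta\zeta_n}\rho_{n,1}$ is subharmonic outside the droplet. Upper bounds on the correlation functions are also due to him \cite{Thoma1,Thoma2}. We need two-sided bounds on the potential itself, and we prove them directly.

\subsection{Control of the moments}

\begin{lemma}[Maximum principle]\label{lem:mp}
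Let $G\in C^2(\R)$ be convex, let $h$ be either $0$ or $\ell(\cdot/R)$, and let $v=\E G(\psi_\xi^\eta-h)$. Suppose that $\Delta v\geq-A\delta^{-d-2}$ on $\{\delta>D\}$, where $A,D>0$. Then the supremum of $v+A\delta^{-d}$ over $\{\delta\geq D\}$ is attained on $\{\delta=D\}$.
\end{lemma}

\begin{proof}
Here $n$ is fixed. By Lemma \ref{lem:add}, $\psi_\xi^\eta$ and its derivatives are bounded by deterministic constants. So $v$ is $C^2$ and tends to $v_\infty=\E G(a(\xi)-h(\infty))$ at infinity. The measures $\xi$ and $\mu_n$ have the same mass. By Newton's theorem, for large $r$, the mean of $\psi^\eta_\xi-h$ over $\partial B_r$ therefore differs from $a(\xi)-h(\infty)$ by at most $c_dr^{2-d}\#\{i:|X_i|>r-1\}$. Jensen's inequality gives
\begin{equation}\label{eq:neutral}
\fint_{\partial B_r}v\geq v_\infty-o(r^{2-d}).
\end{equation}

Let $u=v+A\delta^{-d}$. Take $x_0$ with $\delta(x_0)>D$ and a point $z\in\Sigma_n$ nearest to $x_0$. Then $u\geq v+A|\cdot-z|^{-d}$, with equality at $x_0$. Since $\Delta|x|^{-d}=2d|x|^{-d-2}$, this minorant has a positive Laplacian at $x_0$. Hence the sum of $u$ and a harmonic function has no local maximum in $\{\delta>D\}$.

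It remains to exclude that the supremum is not attained. In that case $u<v_\infty$ everywhere, so $u+\varepsilon g\leq v_\infty$ on a large sphere for some $\varepsilon>0$. The same inequality then holds outside that sphere, which contradicts \eqref{eq:neutral}.
\end{proof}

\begin{proposition}[Exponential moments]\label{prop:moments}
There is $\theta_0>0$ such that, for all $\theta\leq\theta_0$ and $x\in\R^d$,
\[\E e^{\theta\psi_\xi^\eta(x)}\leq C_\theta\]
and
\begin{equation}\label{eq:source}
\E\left[\xi^\eta(x)e^{\theta_0\psi_\xi^\eta(x)}\right]\leq C(1+\delta(x))^{-d-2}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $v$ satisfies the hypothesis of Lemma \ref{lem:mp} with $h=0$ and $D=1/2$. We claim that there is a point $x_0$ with
\begin{equation}\label{eq:x0}
\delta(x_0)\leq1/2,\qquad\Delta v(x_0)\leq CA\qquad\mbox{and}\qquad\sup v\leq v(x_0)+CA.
\end{equation}
Let $\varphi$ be smooth, non-increasing, constant near $0$ and equal to $r^{-d}$ for $r\geq1/2$. By the lemma, $v+A\varphi(\delta)$ has a global maximum at some $x_0$ with $\delta(x_0)\leq1/2$. If $z\in\Sigma_n$ is nearest to $x_0$, then $v+A\varphi(|\cdot-z|)$ is also maximal at $x_0$. This gives \eqref{eq:x0}.

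\smallskip\noindent\textbf{Negative exponents.} Let $v=\E e^{-\theta\psi_\xi^\eta}$ with $\theta>0$. Then
\[\Delta v\geq\theta\,\E\left[\xi^\eta e^{-\theta\psi_\xi^\eta}\right]-\theta\mu_n^\eta v,\]
which is non-negative on $\{\delta\geq1\}$. If $\delta(x)\leq1$, then $\zeta_n\leq C$ on $B_1(x)$. By \eqref{eq:insert}, \eqref{eq:add} and Jensen's inequality,
\[\E\left[\xi^\eta(x)e^{-\theta\psi_\xi^\eta(x)}\right]\geq c\,\E\left[e^{-\theta\psi^\eta_{\xi^{(1)}}(x)}\,\big(e^{-\beta\psi_{\xi^{(1)}}}\big)^\eta(x)\right]\geq c\,\E e^{-(\theta+\beta)\psi_\xi^\eta(x)}\geq c\,v(x)^{1+\beta/\theta}.\]
So $\Delta v\geq cv^{1+\beta/\theta}-Cv$ on $\{\delta\leq1\}$. The right-hand side is bounded below, so \eqref{eq:x0} holds with $A$ independent of $n$. It gives $v(x_0)\leq C$ and then $v\leq C$.

\smallskip\noindent\textbf{Proof of \eqref{eq:source}.} Write $\psi=\psi_{\xi^{(1)}}$ and let $|x-x'|\leq1$. Since $\Delta\psi\leq C$, there is $C_0=C_0(\eta)$ such that
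\[\psi^\eta(x)\leq C_0\fint_{B_2(x')}\psi_+\leq C_0\left(\psi(x')+C+\fint_{B_2(x')}\psi_-\right).\]
Take $\theta_0=\beta/C_0$. Then $e^{\theta_0\psi^\eta(x)-\beta\psi(x')}\leq C\fint_{B_2(x')}e^{\beta\psi_-}$. The expectation of the right-hand side is bounded, by the previous step and \eqref{eq:add}. Now \eqref{eq:insert} and \eqref{eq:add} bound the left-hand side of \eqref{eq:source} by $C(e^{-\beta\zeta_n})^\eta(x)$, and we use \eqref{eq:zeta}.

\smallskip\noindent\textbf{Positive exponents.} For $v=\E e^{\theta_0\psi^\eta_\xi}$, the bound \eqref{eq:source} gives $\Delta v\geq\theta_0\mu_n^\eta v-C(1+\delta)^{-d-2}$. By regularity of $V$, we have $\mu_n^\eta\geq c$ on $\{\delta\leq1/2\}$. Hence \eqref{eq:x0} gives $v\leq C$.
\end{proof}

\begin{lemma}[Removing $k$ particles]\label{lem:remove}
Fix $k\geq1$ and let $\varepsilon(\omega)=\sup_x\,(a(\omega)-a(\omega\cup x))$. There are random variables $J\in[c,1]$, tending to $1$ in probability, such that
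\begin{equation}\label{eq:rhonk}
\rho_{n,k}(x_1,\dots,x_k)=\frac{n!}{(n-k)!\,n^k}\prod_{i<j}e^{-\beta g(x_i-x_j)}\ \E\Big[J^{-1}\prod_iw_{\xi^{(k)}}(x_i)\Big]\leq C\prod_ie^{-\beta\zeta_n(x_i)}.
\end{equation}
Moreover, $\E\varepsilon(\xi^{(k)})\to0$ and $\sup_x\E|\psi_{\xi^{(k)}}(x)-\psi_\xi(x)|\to0$.
\end{lemma}

\begin{proof}
Let $\omega=\xi^{(k)}$. By Proposition \ref{prop:moments} and \eqref{eq:add}, all moments of $e^{-\beta\psi_\omega(x)}$ are bounded. With \eqref{eq:zeta} this gives $\E\int w_\omega^{4/3}\leq Cn$. Since $d\geq 3$, the function $1-e^{-\beta g}$ belongs to $L^4(\R^d)$, and so
\[1-e^{-\beta\varepsilon(\omega)}=\sup_x\frac1n\int\left(1-e^{-\beta g(x-x')}\right)w_\omega(x')\dd x'\leq\frac Cn\|w_\omega\|_{L^{4/3}}.\]
As $\varepsilon\leq C$, we get $\E\varepsilon(\omega)\leq Cn^{-1/4}$.

Given $\omega$, the last $k$ particles have density $J^{-1}n^{-k}\prod_{i<j}e^{-\beta g(x_i-x_j)}\prod_iw_\omega(x_i)$, where $J\leq1$ is the normalizing constant. Integrating one variable at a time and using Lemma \ref{lem:add} gives $J\geq c$. The last display gives $1-J\leq\binom k2\beta\varepsilon(\omega)$. This proves \eqref{eq:rhonk}. Finally, since $\rho_{n,1}$ is bounded and has mass $n$,
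\[\E|\psi_\omega(x)-\psi_\xi(x)|\leq\sum_{j=1}^k\E\varepsilon(\xi^{(j)})+\frac kn\,g*\rho_{n,1}(x)\leq Cn^{-1/4}+Cn^{2/d-1}.\qedhere\]
\end{proof}

\subsection{Convergence to infinite states}

\begin{lemma}[Compactness]\label{lem:compact}
Let $(\psi_j)$ be a sequence of one of the following types.
\begin{itemize}
\item[\rm(a)] $\psi_j=\psi_\xi\circ T_j$ for the gas with $n_j\to\infty$ particles. Here $T_j$ is a rigid motion with $T_j(y\mathbf e)=Rp_j+y\mathbf n(p_j)$, where $p_j\in\partial\Sigma$ and $m(p_j)\to m$.
\item[\rm(b)] $\psi_j$ is an edge state of density $m_j\to m>0$, with constants in {\rm(S2)} independent of $j$.
\item[\rm(c)] $\psi_j=\psi(\cdot+Y_j)$, where $\psi$ is an edge state of density $m$ and $Y_j$ is an independent random vector whose last coordinate is at most $-j$.
\end{itemize}
Then a subsequence converges in law to a state of density $m$ that satisfies the same exponential moment bounds. It is an edge state in cases {\rm(a)} and {\rm(b)}, and a bulk state in case {\rm(c)}. Along this subsequence, the moments of $\psi_j^\eta(x)$ converge and the correlation functions converge weakly.
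\end{lemma}

\begin{proof}
We have $\Delta\psi_j\leq C$ and $\E\int_{B_r}|\psi_j|\leq C_r$. A family of superharmonic functions that is bounded in $L^1_{\rm loc}$ is relatively compact in that space, so the laws are tight. By Skorokhod's theorem, we may assume that a subsequence converges almost surely in $L^1_{\rm loc}$.

The backgrounds converge to $\mu$ in $L^1_{\rm loc}$, and the confining terms converge locally uniformly to $\zeta$. In case (a) this follows from \eqref{eq:taylor}. So the counting measures converge vaguely, which gives (S1). The functions $\psi_j^\eta$ converge locally uniformly, and Fatou's lemma gives (S2). Since $\psi_j\geq\psi_j^\eta-C$, the weights $w$ converge in $L^1_{\rm loc}$.

The numbers of points and the integrals of the weights over bounded sets have bounded moments of all orders, and so does $\psi_j^\eta(x)$. This gives the last assertion. It also allows us to pass to the limit in (S3) when $F$ is bounded, continuous and compactly supported in $x$, which is enough. In case (a) we start instead from \eqref{eq:insert}. There $\psi_{\xi^{(1)}\cup x}$ differs from $\psi_{\xi^{(1)}}+g(\cdot-x)$ by at most $\varepsilon(\xi^{(1)})$. By Lemma \ref{lem:remove}, this error tends to zero, and $\psi_{\xi^{(1)}}\circ T_j$ has the same limit as $\psi_j$.
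\end{proof}

\section{Proof of the sum rule}\label{sec:sumrule}

\subsection{Stationary bulk states}

In this subsection and the next one, $\psi$ is a bulk state of density $m$ that is stationary under all translations. Taking expectations in (S1) shows that $\xi$ has intensity $\E w(0)=m$. The function $\Gamma(x)=\rho_2(0,x)-m^2$ is bounded, but we do not know that it decays. We first give a meaning to its integral against Coulomb kernels.

Let $Q(x)=\E[\psi(0)\psi(x)]$. By stationarity and the moment bounds, $\sup_z\int_{B_1(z)}|Q|<\infty$. By (S1), $\Delta^2Q=\Gamma$ away from the origin. Interior elliptic estimates then show that $\nabla Q$ is continuous and bounded on $\{|x|\geq1/2\}$. Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and define
\[\langle\Gamma,\varphi\rangle=\int\chi\varphi\,\Gamma-\int\nabla Q\cdot\nabla\Delta\big((1-\chi)\varphi\big),\qquad\|\varphi\|_*=\|\chi\varphi\|_{L^1}+\big\|\nabla\Delta\big((1-\chi)\varphi\big)\big\|_{\rm TV},\]
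where TV is the total variation of a measure. Then $|\langle\Gamma,\varphi\rangle|\leq C\|\varphi\|_*$. If $\varphi$ has compact support and $\|\varphi\|_*<\infty$, integration by parts gives $\langle\Gamma,\varphi\rangle=\int\varphi\,\Gamma$.

\begin{lemma}[Coulomb integrals]\label{lem:kernels}
Let $\varphi$ be smooth away from $0$ and homogeneous of degree $2-d$. Let $A_t$ be the linear map that multiplies the last coordinate by $1+t$. Then
\begin{itemize}
\item[\rm(i)] $|B_L|^{-1}\iint_{B_L^2}(\varphi\Gamma)(x-x')\dd x\dd x'\to\langle\Gamma,\varphi\rangle$ as $L\to\infty$,
\item[\rm(ii)] $\int g_K\Gamma\to\langle\Gamma,g\rangle$ and $\int y\,\partial_yg_K\,\Gamma\to\langle\Gamma,y\partial_yg\rangle$ as $K\to\infty$, and
\item[\rm(iii)] $\langle\Gamma,g\circ A_t\rangle=\langle\Gamma,g\rangle+t\langle\Gamma,y\partial_yg\rangle+O(t^2)$ as $t\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
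The third derivatives of $\varphi$ are $O(|x|^{-d-1})$, so $\|\varphi\|_*$ is bounded by a multiple of the $C^3$ norm of $\varphi$ on the unit sphere. This gives (iii).

For (ii), note that $g-g_K=K^{2-d}g^\eta(\cdot/K)$. By scaling, this function and its image under $y\partial_y$ have norm $O(1/K)$.

The quantity in (i) equals $\int\varphi\,\gamma(\cdot/L)\,\Gamma$, where $\gamma(x)=|B_1\cap B_1(x)|/|B_1|$. The function $\gamma$ is radial, equals $1$ at the origin, and has radial derivative $-c(1-r^2/4)_+^{(d-1)/2}$. As $d\geq3$, its third derivatives are finite measures on $\{|x|\geq1\}$. Now consider $\varphi\,(\gamma(\cdot/L)-1)$. The terms of its norm that involve $\chi$ are $O(1/L)$. Its third derivatives are $O(|x|^{-d}/L)$ on $\{1\leq|x|\leq L\}$ and, by scaling, have total variation $O(1/L)$ on $\{|x|\geq L\}$. So its norm is $O(L^{-1}\log L)$.
\end{proof}

\begin{lemma}[The points determine the potential]\label{lem:local}
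As $K\to\infty$, the variable $w(0)$ is the limit in probability of functions of $\xi\cap B_{2K}$. Moreover,
\begin{equation}\label{eq:energy}
\E[(w(0)-m)\psi(0)]=\langle\Gamma,g\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Put $r=\sqrt K$. Expanding the square and using (S3) gives
\[\E\big(\eta_r*(\xi-w)(0)\big)^2=m\int\eta_r^2+\iint\eta_r(x)\eta_r(x')\left(1-e^{-\beta g(x-x')}\right)\E[w(x)w(x')]\dd x\dd x',\]
which tends to zero. Also, $\eta_r*\xi(0)-m=-\Delta\eta_r*\psi(0)$ tends to zero in $L^2$ by \eqref{eq:smooth}. Hence $\eta_r*w(0)\to m$ in $L^2$.

Let $w_K=e^{-\beta g_K*(\xi-m)}$, so that $w=w_Ke^{-\beta\eta_K*\psi}$. By \eqref{eq:smooth}, the oscillation of $\eta_K*\psi$ on $B_r$ is $O(r/K)$ in $L^2$. Therefore $m\,w_K(0)/(\eta_r*w_K)(0)\to w(0)$ in probability. This is the first assertion.

By \eqref{eq:split} and (S3), the left-hand side of \eqref{eq:energy} equals $\int g_K\Gamma+\E[(w(0)-m)\,\eta_K*\psi(0)]$. By stationarity, the last term is
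\[\int\eta_r(x)\,\E[(w(x)-m)\,\eta_K*\psi(x)]\dd x=\E[(\eta_r*w(0)-m)\,\eta_K*\psi(0)]+O(r/K),\]
which tends to zero. We conclude by Lemma \ref{lem:kernels}(ii).
\end{proof}

\subsection{The stress in the bulk}

The next lemma is a Coulomb version of one half of the Gibbs variational principle \cite{LR}.

\begin{lemma}[Minimality]\label{lem:min}
As $L\to\infty$,
\[\beta\mathcal E(\xi\cap B_L)+\Ent(\xi\cap B_L)\leq(f(m)+o(1))|B_L|.\]
\end{lemma}

\begin{proof}
Let $\Omega=B_L$ and $h=\psi-g*(1_\Omega(\xi-m))$. The function $h$ does not change when $g(\cdot-x)$ is added to $\psi$ for some $x\in\Omega$. For $\omega=\{x_i\}\subset\Omega$, let
\[H_\Omega(\omega)=\sum_{i<j}g(x_i-x_j)-m\sum_ig*1_\Omega(x_i).\]
Applying (S3) $N$ times on the event that $\Omega$ contains $N$ points, and summing over $N$, we get
\[\E F(\xi\cap\Omega,h)=\E\left[1_{\xi\cap\Omega=\emptyset}\int F(\omega,h)\,e^{-\beta H_\Omega(\omega)-\beta\sum_{x\in\omega}h(x)}\dd\omega\right].\]
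So, given $h$, the process $\xi\cap\Omega$ has density proportional to $e^{-\beta(H_\Omega+\sum h)}$. Its conditional law therefore minimizes $\Ent+\beta\,\E(H_\Omega+\sum h)$.

Compare it with any fixed process of constant intensity $m$, for which the mean of $\sum h$ is $m\int_\Omega h$. Then average over $h$ and use the convexity of $\Ent$. On processes of intensity $m$, the functionals $\E H_\Omega$ and $\mathcal E$ differ by a constant. We obtain
\[\beta\mathcal E(\xi\cap\Omega)+\Ent(\xi\cap\Omega)+\beta\,\E\int_\Omega h\dd(\xi-m)\leq F_m(\Omega).\]
By (S3) and the definition of $h$,
\[\E\int_\Omega h\dd(\xi-m)=|\Omega|\,\E[(w(0)-m)\psi(0)]-\iint_{\Omega^2}(g\Gamma)(x-x')\dd x\dd x'.\]
All terms are integrable because $\rho_2$ is bounded and $w|\psi|\leq C(1+w^2)$. The right-hand side is $o(|\Omega|)$ by \eqref{eq:energy} and Lemma \ref{lem:kernels}(i).
\end{proof}

Comparing free energies before and after a deformation is the way anisotropy terms are controlled in \cite{LS2,BBNY}. Here the deformation is combined with a change of the number of particles. The density then stays equal to $m$, so no differentiability of $f$ is needed.

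\begin{proposition}[Stress and free energy]\label{prop:bulk}
Every stationary bulk state of density $m$ satisfies
\[\frac\beta2\langle\Gamma,y\partial_yg\rangle-m-\beta m\,\E\psi(0)=f(m).\]
\end{proposition}

\begin{proof}
For $t>0$, let $\xi_t$ be the union of $\xi$ with an independent Poisson process of intensity $tm$. For $t<0$, let $\xi_t$ be obtained by deleting each point of $\xi$ independently with probability $|t|$. In both cases $\xi_t$ has intensity $(1+t)m$. Its two-point function minus $(1+t)^2m^2$ is $c_t\Gamma$, where $c_t=1$ for $t>0$ and $c_t=(1+t)^2$ for $t<0$.

Let $\Omega=B_L$. The process $A_t(\xi_t\cap\Omega)$ has intensity $m$ on the ellipsoid $A_t\Omega$. Its values of $\mathcal E$ and $\Ent$ are
\[\frac{c_t}2\iint_{\Omega^2}\big((g\circ A_t)\Gamma\big)(x-x')\dd x\dd x'\qquad\mbox{and}\qquad\Ent(\xi_t\cap\Omega)-m|\Omega|(1+t)\log(1+t).\]
By Lemma \ref{lem:free}, its free energy $\beta\mathcal E+\Ent$ is at least $((1+t)f(m)-o(1))|\Omega|$. Subtract the inequality of Lemma \ref{lem:min} and let $L\to\infty$. This gives
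\begin{equation}\label{eq:variation}
tf(m)\leq\frac\beta2\big(c_t\langle\Gamma,g\circ A_t\rangle-\langle\Gamma,g\rangle\big)-m(1+t)\log(1+t)+s(t),
\end{equation}
where
\[s(t)=\limsup_{L\to\infty}\frac{\Ent(\xi_t\cap\Omega)-\Ent(\xi\cap\Omega)}{|\Omega|}.\]

To bound $s(t)$, let $b$ be the function of $\xi\cap B_{2K}$ given by Lemma \ref{lem:local}, truncated to $[1/M,M]$. Write $b(x,\omega)$ for its value on the configuration $\omega-x$. We abbreviate $b(0,\xi)$ and $w(0)$ to $b$ and $w$. Replacing a configuration by its restriction to $\Omega$ changes $b(x,\cdot)$ only for $x$ within distance $2K$ of $\partial\Omega$, which accounts for the errors $o(1)$ below. Also, given $\psi$, we have $b(0,\xi_t)=b$ except with probability at most $|t|(m|B_{2K}|+\xi(B_{2K}))$. The errors $O(t^2)$ depend on $K$ and $M$ but not on $L$.

\smallskip\noindent\textbf{Adding points.} Let $t>0$ be small. Write $\omega=\xi_t\cap\Omega$ as the union of the old points $\omega_1$ and the new points $\omega_2$. Their joint density $p$ satisfies
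\[\E\log p=\Ent(\xi\cap\Omega)+|\Omega|\big(tm\log(tm)-tm\big).\]
Let $q(\omega_2\,|\,\omega)$ be the probability of obtaining the subset $\omega_2$ when each $x\in\omega$ is selected independently with probability $tm/b(x,\omega\setminus x)$. The product of $q$ and the density of $\omega$ is a probability density for the pair $(\omega_1,\omega_2)$. By positivity of relative entropy, $\Ent(\omega)\leq\E\log p-\E\log q$. We apply Mecke's formula to the new points and (S3) to the old ones:
\begin{align*}
\frac{\E\log q}{|\Omega|}&=tm\,\E\log\frac{tm}{b(0,\xi_t)}+\E\left[w\log\left(1-\frac{tm}{b(0,\xi_t)}\right)\right]+o(1)\\
&=tm\log(tm)-tm\,\E\log b-tm\,\E[w/b]+O(t^2)+o(1).
\end{align*}
Hence $s(t)\leq tm(\E\log b+\E[w/b]-1)+O(t^2)$. Divide \eqref{eq:variation} by $t$ and let $t\to0^+$, then $K\to\infty$, then $M\to\infty$. By dominated convergence, $\E[w/b]\to1$ and $\E\log b\to\E\log w=-\beta\E\psi(0)$. We obtain
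\[f(m)\leq\frac\beta2\langle\Gamma,y\partial_yg\rangle-m-\beta m\,\E\psi(0).\]

\smallskip\noindent\textbf{Deleting points.} Let $t=-\tau<0$. Let $\omega_1$ and $\omega_2$ be the kept and the deleted points of $\xi\cap\Omega$. Their joint density $p$ satisfies
\[\E\log p=\Ent(\xi\cap\Omega)+m|\Omega|\big((1-\tau)\log(1-\tau)+\tau\log\tau\big).\]
Let $q(\cdot\,|\,\omega_1)$ be the density of the Poisson process on $\Omega$ of intensity $\tau b(x,\omega_1)$. As before, $\Ent(\omega_1)\leq\E\log p-\E\log q(\omega_2\,|\,\omega_1)$. By (S3),
\begin{align*}
\frac{\E\log q}{|\Omega|}&=\tau\,\E\big[w\log(\tau b(0,\xi_t))\big]-\tau\,\E b(0,\xi_t)+o(1)\\
&=\tau m\log\tau+\tau\,\E[w\log b-b]+O(\tau^2)+o(1).
\end{align*}
Hence $s(t)\leq t(m+\E[w\log b-b])+O(t^2)$. Divide \eqref{eq:variation} by $t<0$ and take the same limits. Now $c_t=(1+t)^2$, and we obtain
\[f(m)\geq\frac\beta2\langle\Gamma,y\partial_yg\rangle+\beta\langle\Gamma,g\rangle-m+\E[w\log w].\]
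By \eqref{eq:energy}, $\E[w\log w]=-\beta\langle\Gamma,g\rangle-\beta m\,\E\psi(0)$. So the two bounds on $f(m)$ coincide.
\end{proof}

\subsection{The balance of forces}

Let $P_y$ be the Poisson kernel of the half-space at height $y$, seen as a probability density on horizontal vectors. Suppose that $v$ is bounded and $C^2$, with $\Delta v\geq-Ce^{-y}$ on $\{y\geq D\}$. Then $v+Ce^{-y}$ is bounded and subharmonic there, so
\begin{equation}\label{eq:poisson}
v(y\mathbf e)\leq\int P_{y-D}(z)\,v(z+D\mathbf e)\dd z+Ce^{-D}\qquad\mbox{for }y>D.
\end{equation}
For an edge state, \eqref{eq:rhok} gives $\|\xi^\eta(x)\|_{L^2(\mathbb P)}\leq Ce^{-y}$ when $y\geq1$.

\begin{proof}[Proof of Theorem \ref{th:sumrule}]
\textbf{Existence of a limit.} Apply \eqref{eq:poisson} to $v=\E[U\psi^\eta]$, where $U$ is any random variable with $|U|\leq1$. For $y>D\geq1$ we get
\[\E\left|\psi^\eta(y\mathbf e)-\int P_{y-D}(z)\,\psi^\eta(z+D\mathbf e)\dd z\right|\leq Ce^{-D}.\]
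By the mean ergodic theorem, as $y\to\infty$ the integral converges in $L^2$ to a variable that is invariant under horizontal translations. Letting $D\to\infty$, we see that $\psi^\eta(y\mathbf e)$ converges in $L^1$ to an invariant variable $\psi_\infty$. By (S2), it also converges in $L^2$.

\smallskip\noindent\textbf{Reduction to the mean.} Choose $y_j\to\infty$ along which the convergence is almost sure, and take $\limsup_j\psi^\eta(y_j\mathbf e)$ as the definition of $\psi_\infty$. This function of $\psi$ does not change when $g(\cdot-x)$ is added to $\psi$. So, if one of the events $\{\psi_\infty>\kappa(m)\}$ and $\{\psi_\infty<\kappa(m)\}$ has positive probability, conditioning on it gives another horizontally stationary edge state. It is therefore enough to prove that $\E\psi_\infty=\kappa(m)$ for every such state.

\smallskip\noindent\textbf{Integration by parts.} The functions $\bar\psi=\E\psi$ and $\rho=\E w$ depend only on $y$. The first is bounded and solves $\bar\psi''=\mu-\rho$, so
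\begin{equation}\label{eq:dipole}
\int_0^\infty y\rho(y)\dd y=\E\psi_\infty-\bar\psi(0).
\end{equation}
The weight $w$ vanishes to infinite order at the points of $\xi$ and is $C^1$. So every $\Phi\in C_c^\infty(\R^d)$ satisfies $\int w\,\partial_y\Phi=\beta\int\Phi\,w\,\partial_y(\psi+\zeta)$. Split $\psi$ by \eqref{eq:split} and take expectations. Using (S3) and $\partial_y(\eta_K*g)(0)=0$, we find
\[\frac1\beta\int\rho\,\partial_y\Phi=\int\Phi\rho\zeta'+\iint\Phi(x)\,\partial_yg_K(x-x')\,(\rho_2-\rho\otimes\mu)(x,x')\dd x\dd x'+\E\int\Phi\,(\partial_y\eta_K*\psi)\dd\xi.\]
Since $\bar\psi'=\partial_yg_K*(\rho-\mu)+\partial_y\eta_K*\bar\psi$, this can be written as
\begin{equation}\label{eq:balance}
\frac1\beta\int\rho\,\partial_y\Phi=\int\Phi\,(\rho\zeta'+\mu\bar\psi')+T_1+T_2.
\end{equation}
Here, with the bounded symmetric function $\Gamma_0=\rho_2-\rho\otimes\mu-\mu\otimes\rho+\mu\otimes\mu$,
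\begin{align*}
T_1&=\frac12\iint(\Phi(x)-\Phi(x'))\,\partial_yg_K(x-x')\,\Gamma_0(x,x')\dd x\dd x',\\
T_2&=-\E\int\psi\,\Delta\big(\Phi\,\partial_y\eta_K*\psi\big).
\end{align*}

\smallskip\noindent\textbf{Choice of the test function.} Write $x=(z,y)$ and take
\[\Phi(x)=L^{1-d}\varphi_1(z/L)\varphi_2(y/L),\qquad L\geq K\geq 1.\]
Here $\varphi_1$ and $\varphi_2$ are smooth and compactly supported, $\varphi_1$ is a probability density, and $\varphi_2$ equals $1$ on $[-1,1]$ and is non-decreasing on $(-\infty,0]$. Then $\pi_L=1_{y<0}\,\partial_y\Phi$ is a probability density supported in $\{y\leq-L\}$. Its $L^1$ distance to any fixed translate of itself tends to zero.

Translate $\psi$ by an independent vector of density $\pi_L$. By Lemma \ref{lem:compact}(c), along a sequence $L\to\infty$ we obtain a stationary bulk state $\psi^b$. Call $\Gamma$ its truncated two-point function. In the averages below $\pi_L$ may be replaced by $\pi_L*\eta$, so the convergence given by that lemma applies to them.

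Since $\rho$ decays rapidly as $y\to+\infty$, the left-hand side of \eqref{eq:balance} tends to $m/\beta$. By \eqref{eq:dipole} and an integration by parts on $\{y<0\}$,
\[\int\Phi\,(\rho\zeta'+\mu\bar\psi')=m\int_0^\infty\varphi_2(y/L)\,y\rho(y)\dd y+m\bar\psi(0)-m\int\pi_L\bar\psi\ \longrightarrow\ m\,\E\psi_\infty-m\,\E\psi^b(0).\]

In $T_1$, replacing $\Phi(x)-\Phi(x')$ by $\nabla\Phi(x)\cdot(x-x')$ costs $O_K(1/L)$. The integral over $x'$ that multiplies $\nabla\Phi(x)$ then depends only on $y$, is bounded, and vanishes as $y\to+\infty$. So the horizontal derivatives of $\Phi$ contribute zero, only the part $\pi_L$ of $\partial_y\Phi$ matters, and
\[T_1\longrightarrow\frac12\int y\,\partial_yg_K\,\Gamma.\]

In $T_2$, expand the Laplacian. Since $\Delta\partial_y\eta_K$ is odd, $-T_2$ is the integral of $\E[\psi(x)\psi(x')]$ against
\[\tfrac12(\Phi(x)-\Phi(x'))\,\Delta\partial_y\eta_K(x-x')+2\nabla\Phi(x)\cdot\nabla\partial_y\eta_K(x-x')+\Delta\Phi(x)\,\partial_y\eta_K(x-x').\]
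This kernel is $O(L^{-d}K^{-d-2})$ and is supported in $\{|x|\leq CL,\ |x-x'|\leq K\}$. Hence $|T_2|\leq CK^{-2}$.

Let $L\to\infty$ and then $K\to\infty$ in \eqref{eq:balance}. By Lemma \ref{lem:kernels}(ii),
\[\frac m\beta=m\,\E\psi_\infty-m\,\E\psi^b(0)+\frac12\langle\Gamma,y\partial_yg\rangle.\]
By Proposition \ref{prop:bulk}, this says that $-\beta m\,\E\psi_\infty=f(m)$, that is, $\E\psi_\infty=\kappa(m)$.
\end{proof}

\section{Proofs of the Gumbel behavior}\label{sec:gumbel}

\subsection{Convergence of the correlation functions}

We return to the finite gas.

\begin{proposition}[The exterior potential is deterministic]\label{prop:exterior}
If $D_n\to\infty$, then
\[\sup_{\delta(x)\geq D_n}\E\big(\psi_\xi^\eta(x)-\ell(x/R)\big)^2\xrightarrow[n\to\infty]{}0.\]
\end{proposition}

\begin{proof}
Consider all edge states whose density $m$ lies in $\Delta V(\partial\Sigma)$ and which satisfy (S2) with the constants of Proposition \ref{prop:moments}. Let $S(D)$ be the supremum of $\E(\psi^\eta(D\mathbf e)-\kappa(m))^2$ over these states. We first show that $S(D)\to0$ as $D\to\infty$.

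Take $y_j\to\infty$ and such states $\psi_j$. We may assume that their densities $m_j$ converge to some $m$. The functions $v_j=\E(\psi_j^\eta-\kappa(m_j))^2$ are uniformly bounded. On $\{y\geq1\}$ they satisfy
\[\Delta v_j\geq2\,\E[(\psi^\eta_j-\kappa(m_j))\Delta\psi_j^\eta]\geq-Ce^{-y}.\]
Translate $\psi_j$ by an independent horizontal vector of density $P_{y_j}$. By Lemma \ref{lem:compact}(b), a subsequence converges to an edge state $\psi$. It is horizontally stationary because $P_{y_j}$ is asymptotically invariant under translations. For fixed $D\geq1$ we have $\|P_{y_j-D}-P_{y_j}\|_{L^1}\to0$, so \eqref{eq:poisson} gives, along this subsequence,
\[\limsup_jv_j(y_j\mathbf e)\leq\E(\psi^\eta(D\mathbf e)-\kappa(m))^2+Ce^{-D}.\]
By Theorem \ref{th:sumrule}, the right-hand side tends to zero as $D\to\infty$. This proves that $S(D)\to0$.

Now let $v=\E(\psi_\xi^\eta-\ell(\cdot/R))^2$ and fix $D\geq1$. A point with $\delta(x)=D$ has the form $Rp+D\mathbf n(p)$. By Lemma \ref{lem:compact}(a) and the continuity of $\ell$,
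\[\limsup_{n\to\infty}\ \sup_{\delta=D}v\leq S(D).\]
On $\{\delta>1\}$, the function $\ell(\cdot/R)$ is harmonic and bounded, so \eqref{eq:source} gives
\[\Delta v\geq-2\,\E[(\psi^\eta_\xi-\ell(\cdot/R))\,\xi^\eta]\geq-C\delta^{-d-2}.\]
By Lemma \ref{lem:mp}, $\limsup_n\sup_{\delta\geq D}v\leq S(D)+CD^{-d}$. We conclude by letting $D\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:corr}]
For $\delta(x)\geq D_n$, the quantity $\E|\psi_\xi(x)-\psi_\xi^\eta(x)|=g_1*\rho_{n,1}(x)$ tends to zero uniformly, by \eqref{eq:rhonk}. With Lemma \ref{lem:remove} and Proposition \ref{prop:exterior}, this shows that
\[\sup_{\delta(x)\geq D_n}\E|\psi_{\xi^{(k)}}(x)-\ell(x/R)|\to0.\]
The variables $J^{-1}\prod_ie^{-\beta\psi_{\xi^{(k)}}(x_i)}$ are bounded in $L^2$, and $J\to1$ in probability. So their expectation is $\prod_ie^{-\beta\ell(x_i/R)}+o(1)$, uniformly. Since $\ell$ is bounded, \eqref{eq:rhonk} gives the asymptotics of $\rho_{n,k}$.

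We now remove the assumption that $\Delta V$ is bounded above. Choose $\varepsilon>0$ and $r>1$ such that $\Sigma\subset B_{r-1}$ and $V(x)\geq\varepsilon\log|x|>c_V$ for $|x|\geq r$. Let
\[\widetilde V=\chi_rV+(1-\chi_r)\,\varepsilon\log|x|,\]
where $\chi_r$ is smooth, compactly supported, $[0,1]$-valued and equal to $1$ on $B_r$. Then $\widetilde V\leq V$ is regular, has bounded Laplacian, and has the same $\mu_V$, $c_V$ and $\ell$. With $W=\beta(V_n-\widetilde V_n)\geq0$ and $\mathbf x=(x_1,\dots,x_k)$,
\[\rho_{n,k}(\mathbf x)=\widetilde\rho_{n,k}(\mathbf x)\,e^{-\sum_{i\leq k}W(x_i)}\,\frac{\widetilde\E\big[e^{-\sum_{i>k}W(X_i)}\,\big|\,(X_1,\dots,X_k)=\mathbf x\big]}{\widetilde\E\big[e^{-\sum_iW(X_i)}\big]}.\]
The numerator is at most $1$. By the result for $\widetilde V$ and by \eqref{eq:zeta}, it is at least
\[1-\int_{|x'|\geq rR}\frac{\widetilde\rho_{n,k+1}(\mathbf x,x')}{\widetilde\rho_{n,k}(\mathbf x)}\dd x'\geq1-C\int_{|x'|\geq rR}e^{-\beta\widetilde\zeta_n(x')}\dd x'\geq1-CR^{-2}.\]
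The same holds for the denominator. As $\beta\zeta_n=\beta\widetilde\zeta_n+W$, the result for $V$ follows.

Finally, for fixed $n$, dominated convergence gives
\[\lim_{x\to\infty}e^{\beta\zeta_n(x)}\rho_{n,1}(x)=e^{-\beta c_VR^2}\,\frac{Z_{n,n-1}}{Z_{n,n}}.\]
So \eqref{eq:ratio} follows from the case $k=1$.
\end{proof}

\subsection{Proofs of Theorem \ref{th:radial} and Theorem \ref{th:general}}

Let $\nu_n$ be the measure with density $e^{-\beta\ell(x/R)-\beta\zeta_n(x)}$ on $\R^d\setminus\Sigma_n$.

\begin{lemma}[Poisson approximation]\label{lem:poisson}
For each $n$, let $E_n^1,\dots,E_n^q$ be disjoint Borel sets whose distance to $\Sigma_n$ tends to infinity. Suppose that $\nu_n(E^i_n)\to\tau_i<\infty$. Then the numbers of particles in these sets converge jointly to independent Poisson variables of means $\tau_1,\dots,\tau_q$.
\end{lemma}

\begin{proof}
Let $E_n$ be the union of the sets. The density of $\nu_n$ tends to zero uniformly on $E_n$. Separating the pairs at distance smaller and larger than $K$, we get
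\[\limsup_{n\to\infty}\iint_{E_n^2}\left(1-e^{-\beta g(x-x')}\right)\dd\nu_n(x)\dd\nu_n(x')\leq CK^{2-d}\]
for every $K$. So the factors $e^{-\beta g}$ in Theorem \ref{th:corr} may be dropped in integrals over $E_n^k$. The joint factorial moment of order $(k_1,\dots,k_q)$ therefore converges to $\prod_i\tau_i^{k_i}$, and these moments determine the limit.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:radial} and \ref{th:general}]
By the first bound in \eqref{eq:zeta}, $\nu_n(\delta>\log n)\to0$. In the region $0<\delta\leq\log n$, use the coordinates $x=Rp+y\mathbf n(p)$. By \eqref{eq:taylor} and the continuity of $\ell$, we have there, uniformly,
\begin{equation}\label{eq:nu}
\mathrm d\nu_n=(1+o(1))\,R^{d-1}\lambda(m(p))\,e^{-\beta m(p)y^2/2}\dd\sigma(p)\dd y.
\end{equation}
Put $s=\beta m(p)y^2/2-u_n$, which equals $\beta\zeta_n(x)-u_n+o(1)$. Since $R^{d-1}e^{-u_n}=\sqrt{u_n}$,
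\[\mathrm d\nu_n=(1+o(1))\sqrt{\frac{u_n}{u_n+s}}\ e^{-s}\dd\alpha(p)\dd s.\]
Hence, if $U\subset\R^d$ is a Borel set with $\alpha(\partial U)=0$ and $-\infty<t<t'\leq\infty$, then
\[\nu_n\{x:x/R\in U,\ t<\beta\zeta_n(x)-u_n\leq t'\}\to\alpha(U)\,(e^{-t}-e^{-t'}).\]
Lemma \ref{lem:poisson} gives the first two assertions of Theorem \ref{th:general}.

For a radial potential, apply the same computation near the outer sphere, whose $\alpha$-measure is $A$. The height $y=\sqrt{2u_n/(\beta m)}+t/\sqrt{2\beta mu_n}$ corresponds to $s=t+o(1)$. This proves Theorem \ref{th:radial}.

For the last assertion of Theorem \ref{th:general}, let $\sigma_n$ be the probability measure on $\partial\Sigma$ defined by the left-hand side of \eqref{eq:rn}. Since $r_n$ is of order $\sqrt{\log n}$, we have $\sigma_n(m>m_*+\varepsilon)\to0$ for every $\varepsilon>0$. By \eqref{eq:nu} and the asymptotics of the Gaussian tail,
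\[\nu_n\left(\delta>r_n+\frac t{\beta m_*r_n}\right)=\int e^{-tm(p)/m_*}\dd\sigma_n(p)+o(1)\longrightarrow e^{-t}.\]
We conclude by Lemma \ref{lem:poisson}.
\end{proof}

\section{Appendices}\label{sec:app}

\subsection{Existence of the free energy}\label{sub:free}

The following argument is the subadditivity of \cite{LLS}, combined with the usual comparison of shapes \cite{Fisher}. We write $f_\beta$ to show the dependence on $\beta$.

\begin{lemma}[Thermodynamic limit]\label{lem:free}
For every ellipsoid $\Omega$, the ratio $F_m(L\Omega)/|L\Omega|$ converges as $L\to\infty$ to a finite limit $f_\beta(m)$ that does not depend on $\Omega$. It is continuous in $m$ and satisfies
\[f_\beta(m)=m\log m+m\,f_{\beta m^{1-2/d}}(1)\qquad\mbox{and}\qquad-1-C_d\,\beta\leq f_\beta(1)\leq-1.\]
\end{lemma}

\begin{proof}
Let $U$ be a bounded Borel set. Among the processes of intensity $m$ on $U$, the Poisson process minimizes $\Ent$, with value $(m\log m-m)|U|$, and it has $\mathcal E=0$. The kernel $\tilde g=g*\eta*\eta$ is positive definite, and $g-\tilde g$ is non-negative and integrable. So any process of intensity $m$ satisfies
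\[\mathcal E\geq-\frac12\left(m\tilde g(0)+m^2\int(g-\tilde g)\right)|U|.\]
This bounds $F_m(U)/|U|$ above and below, and gives the stated bounds on the limit.

Both $\mathcal E$ and $\Ent$ are additive for independent processes of intensity $m$ on disjoint sets. Hence $F_m$ is subadditive. Let $f$ be the infimum of $F_m(\square)/|\square|$ over all cubes $\square$. Tiling by translates of one cube shows that $\limsup_LF_m(LU)/|LU|\leq f$ whenever $|U|>0$ and $|\partial U|=0$. Apply this to $\Omega$ and to $\square\setminus\Omega$, where $\square$ is a cube containing $\Omega$. Since
\[f|L\square|\leq F_m(L\Omega)+F_m(L(\square\setminus\Omega)),\]
the ratio for $\Omega$ converges to $f$.

The scaling relation follows by dilating the processes by $m^{1/d}$. Finally, $\beta\mapsto f_\beta(1)$ is a finite infimum of affine functions, so it is continuous on $(0,\infty)$.
\end{proof}

In particular $\lambda(m)\leq m/e$, and $\lambda(m)\to m/e$ as $\beta\to0$.

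\subsection{The harmonic trap}\label{sub:harmonic}

Let $V(x)=|x|^2/(2d)$. Then $V_n=V$, the droplet is the ball of unit volume, and $m=1$. The constant of Theorem \ref{th:radial} is $A=d\,e^{f(1)}/(r_*\sqrt{2\beta})$. Moreover $Z_{n,n-1}=Z_{n-1,n-1}$, so summing \eqref{eq:ratio} gives
\begin{equation}\label{eq:expansion}
\log Z_{n,n}=-\frac d{d+2}\,\beta c_V\,n^{1+2/d}-f(1)\,n+o(n).
\end{equation}
An expansion to this order was proved by Leblé and Serfaty \cite{LS1}. Comparing the two identifies $f(1)$, up to normalization conventions, with the minimum of their free energy functional.

By Theorem \ref{th:corr}, the limit of $e^{\beta\zeta_n}\rho_{n,1}$ at infinity is of order one. The far-field bound stated in \cite[Proposition 4.1]{Thoma2} for $d\geq 3$ carries an additional factor $e^{-c\beta n^{2/d}}$. Such a factor appears to be incompatible with the classical leading term of \eqref{eq:expansion}. The confinement estimates of \cite{Thoma2} are consistent with our results, and none of them is used in our proofs.

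\end{document}
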